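\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\JJ}{{\mathcal J}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\ov}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Simple groups of analytic circle diffeomorphisms]{Finitely generated simple groups of analytic circle diffeomorphisms}
\author{Claude}
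\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the group of orientation preserving real analytic diffeomorphisms of the circle. Herman showed that $G$ is simple. The corresponding smooth group contains infinite simple groups which are finitely generated, such as Thompson's group $T$, but $T$ does not embed in $G$. Runge's theorem was used by Ch\'eritat and by Biswas to obtain holomorphic germs with prescribed invariant compacts as limits of maps of finite order. We adapt this technique to groups, and construct infinite simple subgroups of $G$ with three generators. More generally, every finitely generated subgroup of $G$ lies in continuum many pairwise non-isomorphic finitely generated simple subgroups of $G$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A diffeomorphism of the circle $\bbT=\bbR/\bbZ$ is real analytic if it extends holomorphically to an annulus around $\bbT$ in the cylinder $\bbC/\bbZ$. We denote by $G$ the group of those which preserve orientation. Herman \cite{herman} proved that $G$ is simple. Its finitely generated subgroups, on the other hand, often behave like linear groups. Those with an exceptional minimal set are virtually free (\cite{ghys}). Those with a finite orbit are residually finite, because up to finite index they are separated by their jets at a point.

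\medskip

The question treated here is whether an infinite finitely generated subgroup of $G$ can be simple. For $C^\infty$ diffeomorphisms the answer has been known since Ghys and Sergiescu \cite{ghysser} constructed a smooth action of Thompson's group $T$. More recently Hyde and Lodha \cite{hydelodha}, and Matte Bon and Triestino \cite{mbt}, found finitely generated simple groups acting on the line. In all these examples simplicity is proved with elements of small support, which do not exist in $G$, and $T$ has no faithful analytic action on the circle. We refer to \cite[Section 11]{navas} for this fact and for a discussion of how little is known algebraically about subgroups of $G$. We know of no earlier example of an infinite finitely generated simple subgroup of $G$.

\medskip

We show that such subgroups exist, and that they exhaust $G$:

\begin{theorem}\label{simple}
Every finitely generated subgroup $\Lambda_0$ of $G$ is contained in an infinite simple subgroup of $G$ generated by $\Lambda_0$ and three further elements. In particular there is an infinite simple group with three generators acting faithfully on the circle by real analytic diffeomorphisms.
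\end{theorem}

This is an analogue inside $G$ of the embedding of countable groups in finitely generated simple groups (\cite{hall}, \cite{schupp}). It presents $G$ as a directed union of simple groups, so it also contains Herman's theorem for the circle.

\medskip

The method comes from the construction of hedgehogs by Biswas \cite{biswas}, which builds on work of P\'erez-Marco \cite{perezmarco} and Ch\'eritat \cite{cheritat}. There a germ is the limit, on a fixed disk, of maps of finite order. At each step Runge's theorem is used to prescribe the shape of a linearization domain, and the perturbation is the flow of an entire vector field for a time so short that it is univalent on the disk. We use the same device to find words in the generators which are close to a rotation on an annulus of prescribed shape.

The new ingredient is a closing lemma. If the annulus reaches a small disk far from the circle, then a perturbation of one generator with its singularities in that disk gives the word exactly finite order. Different words use different disks, so infinitely many relations $W^q=\id$ can be imposed one after the other. The idea of forcing simplicity by relations which are large prime powers is borrowed from a construction of abstract groups by Osin and Thom \cite{osinthom}.

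\medskip

The construction is flexible enough to give many examples:

\begin{theorem}\label{many}
For each $\Lambda_0$ there are $2^{\aleph_0}$ pairwise non-isomorphic groups as in Theorem \ref{simple}, each containing elements of arbitrarily large prime order. In particular $G$ has finitely generated simple subgroups with unsolvable word problem.
\end{theorem}

We do not know whether $G$ contains an infinite simple group which is finitely presented.

\medskip

Section 2 contains the approximation result and the closing lemma. The groups are constructed in Section 3.

\section{Outline of the construction}

Let $\CC=\bbC/\bbZ$, $B_r=\{z\in\CC : |\Im z|<r\}$, $B_\infty=\CC$ and $R_\alpha(z)=z+\alpha$. For $E\subset\CC$ we write $E^\pm$ for the union of $E$ and its image under complex conjugation, and call $E$ {\it symmetric} if $E=E^\pm$. A function, map or vector field is {\it real} if it commutes with conjugation. For a symmetric open set $U$, let $\OO(U)$ be the real Banach space of bounded real holomorphic functions on $U$, with the supremum norm. For $E$ compact put $\PP(E)=\OO(\CC-E^\pm)$. Vector fields are identified with functions, and a map $g$ close to a given map $g_0$ is identified with the function $g-g_0$. An element of $G$ and its holomorphic extensions are denoted by the same letter.

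We will use the following consequences of the Cauchy estimates without further mention. The composition $g_1\circ g_2$ depends smoothly on $(g_1,g_2)$, for the supremum norms, as long as the image of $g_2$ stays in a compact subset of the domain of $g_1$. The inverse of a univalent map depends smoothly on the map, on any relatively compact part of the image.

\medskip

Fix an irrational number $\alpha_0\in(0,1)$ and the entire vector fields
$$
\partial=\frac{\partial}{\partial z},\qquad Z=(3+\sin 2\pi z+\sin 4\pi z)\,\partial .
$$
The flow of $Z$ on $\bbT$ is periodic. Let $t_0$ be an irrational multiple of its period, and let
$$
\Lambda=\langle \Lambda_0,\ R_{\alpha_0},\ \exp(t_0Z)\rangle\subset G .
$$
For $X\in\{\partial,Z\}$ the times $t$ with $\exp(tX)\in\Lambda$ are dense in $\bbR$. The group $\Lambda$ will never be perturbed. Our simple groups are obtained by adjoining to it one more diffeomorphism.

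\subsection{Approximation by normal subgroups}

\begin{lemma}\label{comm}
Let $g\in G$, $g\neq\id$. There is $X\in\{\partial,Z\}$ such that $Y=X-g_*X$ is not constant. On some strip $B_r$ we have, as $t\to0$,
$$
\exp(tX)\circ g\circ\exp(-tX)\circ g^{-1}=\id+tY+O(t^2).
$$
\end{lemma}

\noindent{\bf Proof:} If $g$ is not a rotation, take $X=\partial$. If it is, take $X=Z$. Then $Y$ has mean zero, and $Y\neq0$ since no nontrivial rotation preserves $Z$. The expansion holds because $g\circ\exp(-tX)\circ g^{-1}=\exp(-tg_*X)$. $\diamond$

\medskip

The next proposition plays the role of \cite[Proposition 2.1]{biswas}. Its proof also uses vector fields tangent to a non-discrete group, as in \cite{nakai}, and the approximation of isotopies of \cite{al}, \cite{fr}.

\begin{prop}\label{approx}
Let $\Delta$ be a nontrivial normal subgroup of $\Lambda$. There is $h\in(0,\infty]$, with $h=\infty$ if $\Delta=\Lambda$, such that the following holds. Let $(g_s)_{0\le s\le1}$ be a piecewise smooth path of real univalent maps from a neighbourhood of $\ov{B_r}$ into $B_h$, with $g_0=\id$. Then $g_1$ is a uniform limit on $B_r$ of elements of $\Delta$ which extend holomorphically to $B_r$.
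\end{prop}

\noindent{\bf Proof:} Let $\mathfrak l(\Delta,h)$ be the set of real holomorphic vector fields $Y$ on $B_h$ with the following property: for all $\rho<h$ and $\epsilon>0$ there are $t\in(0,\epsilon)$ and $g\in\Delta$, holomorphic on $B_\rho$, with $|g-\id-tY|<\epsilon t$ on $B_\rho$. This set is closed under locally uniform limits. Euler's polygon method, applied to the iterates $g^{\lfloor T/t\rfloor}$, gives:

\smallskip

\noindent$(*)$ {\it Let $Y\in\mathfrak l(\Delta,h)$ and let $E\supset\bbT$ be compact and connected. If the flow of $Y$ keeps $E$ in $B_h$ for times in $[0,T]$, then $\exp(TY)$ is a uniform limit of elements of $\Delta$ on a neighbourhood of $E$.}

\smallskip

In particular, for $\rho<h$ and $t$ small, $\exp(tY)$ and its inverse are limits of elements of $\Delta$ on $B_\rho$. Since $\exp(tY_1)\circ\exp(tY_2)=\id+t(Y_1+Y_2)+O(t^2)$, the set $\mathfrak l(\Delta,h)$ is a vector space. The commutator of $\exp(tX)$ and $\exp(tY)$ is $\id\pm t^2[X,Y]+O(t^3)$, and $\Delta$ is normal. Hence $[X,Y]\in\mathfrak l(\Delta,h)$ whenever $X\in\mathfrak l(\Lambda,\infty)$ and $Y\in\mathfrak l(\Delta,h)$.

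Conjugating by powers of $R_{\alpha_0}$ and passing to the limit, we see that $\mathfrak l(\Delta,h)$ is invariant under all rotations. So its complexification contains $e_n=e^{2\pi inz}\partial$ as soon as one of its elements has nonzero $n$-th Fourier coefficient. Recall that $[e_j,e_n]=2\pi i(n-j)e_{j+n}$.

The fields $\partial$ and $Z$ are entire, so their flows extend to any given strip for short times. Therefore they belong to $\mathfrak l(\Lambda,\infty)$. The complexification of this space then contains $e_n$ for $|n|\le2$, and, taking brackets, for all $n$. For a general $\Delta$, Lemma \ref{comm} gives $h>0$ with $\mathfrak l(\Delta,h)\neq0$. The complexification contains some $e_n$, and bracketing at most twice with the $e_j$ gives all of them. Thus $\mathfrak l(\Delta,h)$ contains all real trigonometric polynomials.

Now take $r'>r$ close to $r$. The field $Y_s=(\partial_sg_s)\circ g_s^{-1}$ is real and holomorphic near the closed annulus $g_s(\ov{B_{r'}})$, each of whose two complementary components contains an end of $\CC$. By Runge's theorem $Y_s$ is a uniform limit on this annulus of trigonometric polynomials, which we may take to be real. By compactness we may also take them piecewise constant in $s$. By Gronwall's inequality $g_1$ is approximated on $\ov{B_r}$ by a finite composition of flows of real trigonometric polynomials, along which the image of $\ov{B_r}$ stays in $B_h$. We conclude by applying $(*)$ to each of these flows. $\diamond$

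\subsection{Families with a free singularity}

We use the coordinate $w=e^{-2\pi iz}$ to describe some annuli. Let $\ell$ be the circle $\{|w|=2\}$ and let $h_0=\frac1{2\pi}\log\frac32$. For $c\in\ell$, let $\Omega(c)$ be the closed annulus bounded by the circle with diameter $[-3c/4,c]$ in the $w$-plane and by its reflection in the unit circle. It is symmetric, it contains $\ov{B_{h_0}}$, and it meets $\ell$ only at $c$.

\begin{defn}
A {\em family} $\FF$ consists of:
\begin{itemize}
\item a point $c\in\ell$ and a symmetric open set $U\supset\Omega(c)$;
\item a closed disk $S\subset U$ centered at $c$ and disjoint from $\ov{B_{h_0}}$;
\item a $C^1$ map $\Psi$ from a ball around $0$ in $\PP(S)$ to $\OO(U)$, such that $\Psi(0)$ has Lipschitz constant less than $1/2$ on $U$ for the flat distance of $\CC$.
\end{itemize}
The {\em members} of $\FF$ are the functions $f=p+\Psi(p)\in\OO(B_{h_0})$, and its {\em center} is $\Psi(0)$. The ball is taken so small that $x_f=\id+f$ belongs to $G$ for every member $f$.
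\end{defn}

Thus the singularity of a member in $S$ is that of $p$, and can be prescribed freely. The correction $\Psi(p)$ will serve to preserve the relations imposed at earlier stages. We write $\FF'\subset\FF$ if every member of $\FF'$ is a member of $\FF$.

Let $F=\Lambda*\langle x\rangle$ be the free product of $\Lambda$ with an infinite cyclic group. We call its elements {\it words}. For a word $u$, let $u_f\in G$ be obtained by substituting $x_f$ for $x$. For $f$ near a given $f_0$ in $\OO(B_{h_0})$, the map $u_f$ is holomorphic on a fixed strip and depends smoothly on $f$. This strip may be very thin. The following lemma allows us to reach $S$ from it.

\begin{lemma}\label{reach}
Let $c\in\ell$, $0<\delta<h_0$ and $\Im\zeta=\delta$. There is $H\in G$, joined to the identity by a piecewise smooth path of real univalent maps from a neighbourhood of $\ov{B_\delta}$ to $\CC$, such that $H(\ov{B_\delta})\subset\Omega(c)$ and $H(\zeta)=c$.
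\end{lemma}

\noindent{\bf Proof:} Composing with rotations, we may assume that $\zeta$ and $c$ are the points $w=\rho:=e^{2\pi\delta}$ and $w=2$. Consider the maps $w\mapsto(w-s)/(1-sw)$ for $0\le s\le(2-\rho)/(2\rho-1)$. As $s<1/\rho$, they have no zeros or poles in $\{1/\rho\le|w|\le\rho\}$. The last of them sends $\{|w|=\rho\}$ to a circle with diameter $[-a,2]$, where $1<a\le\rho<3/2$, and sends $\rho$ to $2$. $\diamond$

\medskip

We also need two lemmas about singularities supported on an arc. The first provides an annulus whose boundary is moved inwards by $R_{-\alpha_0}$ except along a short arc.

\begin{lemma}\label{split}
Let $\Im\zeta=\delta>0$, let $\eta>0$ be small, and let $Q$ be the closed square with center $\zeta$ and side $6\eta$. There are a symmetric annulus $D\supset\bbT$ bounded by two graphs over $\bbT$, a symmetric domain $D^+$ with $D\subset D^+\subset B_{\delta+2\eta}$, and a closed arc $I\subset\partial D\cap Q$, such that:
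\begin{enumerate}
\item $R_{-\alpha_0}(\ov D)\subset D^+$.
\item Every $e\in\OO(D)$ can be written as $e=e^++\phi$, where $e^+\in\OO(D^+)$ and $\phi\in\PP(I)$ are given by bounded linear operators applied to $e$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof:} Let $J=\{\theta\in\bbT:|\theta-\Re\zeta|<\eta\}$. Take a real trigonometric polynomial of mean zero which is negative outside $J$. Since $\alpha_0$ is irrational, it has the form $\psi(\theta+\alpha_0)-\psi(\theta)$ for a real trigonometric polynomial $\psi$. After scaling, $|\psi|<\eta$ on $\bbT$. Let $Q_0$ be the open square with center $\zeta$ and side $4\eta$, and put
$$
D=\{|\Im z|<\delta+\psi(\Re z)\},\qquad D^+=D\cup Q_0^\pm,\qquad I=\partial D\cap Q .
$$
A point $\theta+iy$ of $R_{-\alpha_0}(\ov D)$ satisfies $|y|\le\delta+\psi(\theta+\alpha_0)$. If $\theta\notin J$ it lies in $D$. If $\theta\in J$ it lies in $D\cup Q_0^\pm$, because $|y|<\delta+\eta$. This proves (1).

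For (2) we use Vitushkin's localization operator. Extend $e$ by zero outside $D$. Let $\chi$ be a smooth function supported in $Q$ and equal to $1$ on $Q_0$, and let
$$
\phi_0(z)=\chi(z)e(z)-\iint e(\omega)\,\bar\partial\chi(\omega)\,\cot\pi(z-\omega)\,dA(\omega).
$$
Then $\phi_0$ is bounded by a constant times $\|e\|$. As a distribution $\bar\partial\phi_0=\chi\,\bar\partial e$, which is supported on $I$. So $\phi(z)=\phi_0(z)+\ov{\phi_0(\bar z)}$ belongs to $\PP(I)$. Since $\bar\partial(e-\phi)=0$ on $D^+$, the function $e-\phi$ defines an element $e^+$ of $\OO(D^+)$. $\diamond$

\medskip

The second lemma transports a singularity by a univalent map.

\begin{lemma}\label{transport}
Let $D,I$ be as above, and let $K_0$ be a bounded real univalent map on a symmetric neighbourhood $D'$ of $\ov D$. Let $S_1\subset\{\Im z>0\}$ be a closed disk with $K_0(I)\subset\inte S_1$. There are a symmetric neighbourhood $D''\subset D'$ of $\ov D$ and smooth maps
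$$
(K,\phi)\mapsto T_K\phi\in\PP(S_1),\qquad (K,\phi)\mapsto N_K\phi\in\OO(D''),
$$
defined for real $K$ close to $K_0$ on $D'$ and linear in $\phi\in\PP(I)$, such that $T_K\phi$ extends holomorphically to $\CC-K(I^\pm)$ and
$$
(T_K\phi)\circ K=\phi+N_K\phi\quad\hbox{on } D.
$$
\end{lemma}

\noindent{\bf Proof:} Choose a symmetric annulus $D''\supset\ov D$ with $\ov{D''}\subset D'$. Any $K$ close to $K_0$ is univalent near $\ov{D''}$. Let $C\subset D''$ consist of a Jordan curve surrounding $I$ closely, whose image under $K_0$ lies in $\inte S_1$, together with its reflection. Orient both curves positively. For $z$ outside the curves $K(C)$ put
$$
T_K\phi(z)=\frac1{2i}\int_C\phi(\omega)\,K'(\omega)\cot\pi(z-K(\omega))\,d\omega .
$$
This defines an element of $\PP(S_1)$ depending smoothly on $(K,\phi)$. Shrinking $C$ extends it to $\CC-K(I^\pm)$.

The kernel $\pi K'(\omega)\cot\pi(K(z)-K(\omega))$ differs from $1/(z-\omega)$ by a function holomorphic near the diagonal. By Cauchy's formula, $(T_K\phi)\circ K-\phi$ therefore extends holomorphically across $I^\pm$. Call the extension $N_K\phi$. Its values on $\partial D''$ are given by the integral above minus $\phi$, so they depend smoothly on $(K,\phi)$. By the maximum principle the same is true in $\OO(D'')$. $\diamond$

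\subsection{Closing up a word}

We can now state the inductive step.

\begin{prop}\label{closing}
Let $\FF$ be a family with center $f_0$, and let $u,v$ be words with $u_{f_0}\neq\id$. Let $\Delta$ be a nontrivial normal subgroup of $\Lambda$, and let $\epsilon>0$. Then there are a word $\xi$, a word $m$ in the normal closure of $u$, and an element $\gamma\in\Delta$, with $\gamma\neq\id$ if $v=1$, such that the following holds for
$$
W=m^{-1}\,\xi^{-1}\,v\gamma\,\xi .
$$

For every sufficiently large prime $q$ there are an integer $0<j<q$ and a family $\FF'\subset\FF$, whose center is $\epsilon$-close to $f_0$ on $B_{h_0}$, such that $W_f$ is conjugate to $R_{j/q}$ for every member $f$ of $\FF'$.
\end{prop}

\noindent{\bf Proof:} Let $\FF$ be given by $c,U,S,\Psi$. We write $x_0,u_0,v_0,\dots$ for the values of words at $f_0$.

\medskip

{\it Step 1: the words $\xi$ and $m$.} Let $h$ be given by Proposition \ref{approx} for $\Delta$, and let $X,Y$ be given by Lemma \ref{comm} for $u_0$. We will take
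$$
m=\exp(tX)\,u\,\exp(-tX)\,u^{-1}
$$
for a small $t>0$ with $\exp(tX)\in\Lambda$. Choose $0<r_0<\min(h,h_0)$ so small that, for all small $t$ and all $f$ near $f_0$:

\begin{itemize}
\item[(a)] $m_f$ is holomorphic on $B_{r_0}$, where it depends smoothly on $f$, and $m_0=\id+tY+O(t^2)$ on $B_{r_0}$.
\item[(b)] The maps $\id+s(v_0^{-1}-\id)$, $0\le s\le1$, are univalent from $B_{r_0}$ into $B_h$. The map $v_f$ is holomorphic, and depends smoothly on $f$, on a neighbourhood of the closure of $v_0^{-1}(B_{r_0})$.
\end{itemize}

Let $\delta=r_0/2$. The function $\Im Y$ has mean zero on the circle $\{\Im z=\delta\}$. It does not vanish identically there, as $Y$ is real and not constant. So we can choose $\zeta$ with $\Im\zeta=\delta$ and $\Im Y(\zeta)<0$.

Choose $c'\in\ell\cap\inte S$, $c'\neq c$, so close to $c$ that $\Omega(c')\subset U$. Choose a closed disk $S_2\subset S$ centered at $c'$ and disjoint from $\Omega(c)$. This disk is reserved for the family $\FF'$.

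Let $H$ be given by Lemma \ref{reach} for $c$ and $\zeta$. Take $\delta<r_1<r_2<r_3<r_0$, with $r_3$ so close to $\delta$ that the path from $\id$ to $H$ is univalent near $\ov{B_{r_3}}$ and $H(\ov{B_{r_3}})\subset U-S_2^\pm$. By the Lipschitz bound the maps $\id+sf_0$, $0\le s\le1$, are univalent on $U$. So the path continues from $H$ to $x_0\circ H$. By Proposition \ref{approx}, applied to $\Lambda$, there are $H_1,H_2\in\Lambda$ approximating $H$ and $x_0\circ H$ as well as we wish on a neighbourhood of $\ov{B_{r_3}}$. Put
$$
\xi=H_2^{-1}\,x\,H_1 .
$$
Then $\xi_0$ is as close to the identity on $B_{r_3}$ as we wish. We fix first $H_1,H_2$ and then $t$ so that:

\begin{itemize}
\item[(c)] $H_1$ is univalent near $\ov{B_{r_3}}$, $H_1(\ov{B_{r_3}})\subset U-S_2^\pm$, and $H_1(\zeta)\in\inte S-\Omega(c')$. The map $H_2^{-1}$ is univalent near $x_0H_1(\ov{B_{r_3}})$.
\item[(d)] $\xi_0$, $m_0$ and $\xi_0m_0$ map $\ov{B_{r_1}}$ univalently into $B_{r_2}$, and $\zeta\notin m_0(\ov{B_\delta})$.
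\item[(e)] For every real $\kappa$ close enough to the identity on $B_{r_3}$, the map
$$
V=\xi_0\,m_0\,\kappa\,R_{\alpha_0}\,\kappa^{-1}\,\xi_0^{-1}
$$
is so close to $R_{\alpha_0}$ that $V\neq\id$ and the maps $\id+s(V-\id)$, $0\le s\le1$, are univalent from a neighbourhood of $\ov{B_{r_2}}$ into $B_{r_0}$.
\end{itemize}

The last part of (d) holds because $m_0^{-1}(\zeta)=\zeta-tY(\zeta)+O(t^2)$ has imaginary part greater than $\delta$. By (b), (e) and Proposition \ref{approx}, the map
$$
\gamma_*=v_0^{-1}\,V
$$
is a uniform limit on $B_{r_2}$ of elements of $\Delta$. With $\gamma_*$ in place of $\gamma$, the value of $W$ at $f_0$ would be exactly $\kappa R_{\alpha_0}\kappa^{-1}$.

\medskip

{\it Step 2: the map $\kappa$.} By (d) there is $r\in(\delta,r_1)$ with $\zeta\notin m_0(\ov{B_r})$. Choose a closed disk $S_1\subset S$ centered at $H_1(\zeta)$ and disjoint from $S_2$, from $\Omega(c')$ and from $H_1m_0(\ov{B_r})$. Choose $\zeta'\in B_r-\ov{B_\delta}$ with $b:=H_1(\zeta')\in\inte S_1$, and let
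$$
P(z)=\cot\pi(z-b)+\cot\pi(z-\bar b),
$$
which is an element of $\PP(S_1)$.

Write $A_f=\xi_f\,m_f$. Denote by a dot the derivative at $\tau=0$ along the curve of members $f=\tau P+\Psi(\tau P)$, and put
$$
\Theta=\frac{\dot A-\dot v\circ v_0^{-1}\circ A_0}{A_0'}-\frac{\dot\xi}{\xi_0'} .
$$
The function $\dot f=P+D\Psi(0)P$ is meromorphic on $U$, with poles exactly at $b$ and $\bar b$. Hence $\dot\xi$ is meromorphic on $B_{r_3}$, with poles exactly at $\zeta'$ and $\bar\zeta'$. The functions $\dot A=\dot\xi\circ m_0+(\xi_0'\circ m_0)\,\dot m$ and $\dot v\circ v_0^{-1}\circ A_0$ are holomorphic on $B_r$, by the choice of $S_1$ and by (a), (b), (d). So $\Theta$ has a pole in $B_r$, and it is not constant on $\bbT$.

Choose a real trigonometric polynomial $\beta$ with $\int_\bbT\Theta\beta'\neq0$, and let $\kappa=(\id+\sigma\beta)^{-1}$ for a small real $\sigma\neq0$. Then
\begin{equation}\label{mean}
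\int_\bbT\frac{\Theta\circ\kappa}{\kappa'}=\int_\bbT\Theta\,(1+\sigma\beta')^2\neq0,
\end{equation}
because the integral is a polynomial in $\sigma$ with nonzero linear coefficient. We take $\sigma$ so small that (e) applies. We may also assume that, for $\eta$ small and $Q$ as in Lemma \ref{split},
\begin{equation}\label{position}
H_1\kappa(Q)\subset\inte S_1,\qquad \kappa(\ov{B_{\delta+3\eta}})\subset B_r-\{\zeta',\bar\zeta'\}.
\end{equation}
Fix such an $\eta$, and let $D,D^+,I$ be given by that lemma. Let $D'$ be a symmetric neighbourhood of $\ov D$ with $\ov{D'}\subset B_{\delta+3\eta}$ and $R_{-\alpha_0}(\ov{D'})\subset D^+$. Apply Lemma \ref{transport} to $K_0=H_1\kappa$ and $S_1$.

\medskip

{\it Step 3: the conjugacy equation.} The unknowns are $a\in\OO(D^+)$, $\phi\in\PP(I)$ and $\tau\in\bbR$, all near $0$. The parameters are a real number $\alpha$ near $\alpha_0$, a real map $\gamma$ near $\gamma_*$ on $B_{r_2}$, and $p\in\PP(S_2)$ near $0$. Put
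$$
k=\kappa\circ R_{\alpha_0}\circ(\id+a),\qquad K=H_1\circ k\circ R_{-\alpha},
$$
$$
\hat p=T_K\phi+\tau P+p\in\PP(S),\qquad f=\hat p+\Psi(\hat p).
$$
Here $K$ is a map on $D'$ which is close to $K_0$ and depends smoothly on $(a,\alpha)$. The function $f$ is a member of $\FF$, and it is a $C^1$ function of all the variables with values in $\OO(U-S_1^\pm-S_2^\pm)$. Consider
\begin{equation}\label{equation}
E=\xi_f\circ m_f\circ k\ -\ v_f\circ\gamma\circ H_2^{-1}\circ x_f\circ K .
\end{equation}

We claim that $E$ is a $C^1$ function of the unknowns and parameters with values in $\OO(D)$. In the first term, the letter $x$ of $\xi$ is evaluated on $H_1m_fk(D)$. By (c), (\ref{position}) and the choice of $S_1$, this set stays in a compact subset of $U-S_1^\pm-S_2^\pm$. In the second term, Lemma \ref{transport} gives
\begin{equation}\label{singular}
x_f\circ K=K+\phi+N_K\phi+\big(\tau P+p+\Psi(\hat p)\big)\circ K\quad\hbox{on }D .
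\end{equation}
The function in parentheses is holomorphic on a fixed neighbourhood of $K_0(\ov{D'})$, by (c) and (\ref{position}). So $x_f\circ K$ is a $C^1$ function of the variables, and it is uniformly close to $x_0K_0$. By (b), (c), (d) and (e) it may be composed with $v_f\circ\gamma\circ H_2^{-1}$. This proves the claim.

At the base point $(a,\phi,\tau)=0$, $(\alpha,\gamma,p)=(\alpha_0,\gamma_*,0)$, both terms of (\ref{equation}) are equal to
$$
g:=A_0\,\kappa\,R_{\alpha_0}=v_0\,\gamma_*\,\xi_0\,\kappa ,
$$
so $E=0$. The map $g$ is univalent near $\ov{B_{\delta+3\eta}}$.

\medskip

{\it Step 4: the linearized equation.} Let $\LL$ be the derivative of $E$ with respect to $(a,\phi,\tau)$ at the base point, divided by $g'$. We show that $\LL$ has a bounded right inverse.

When $\phi=0$ the function $f$ does not depend on $a$. Therefore
\begin{equation}\label{cobound}
\LL(a,0,0)=a-a\circ R_{-\alpha_0}.
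\end{equation}
When $\phi$ varies, the only contribution to the derivative which need not extend to $D''$ comes from the term $\phi$ in (\ref{singular}). Hence
$$
\LL(a,\phi,\tau)=a-\mu\,\phi+\KK(a,\phi)+\tau y,\qquad \mu=\frac1{(x_0K_0)'} ,
$$
where $\KK$ is a bounded operator into $\OO(D'')$ and $y\in\OO(D'')$. Differentiating (\ref{equation}) in $\tau$, and using $\gamma_*\xi_0\kappa=v_0^{-1}A_0\kappa R_{\alpha_0}$, we find
$$
y=\left(\frac1{\kappa'}\cdot\frac{\dot A-\dot v\circ v_0^{-1}\circ A_0}{A_0'}\circ\kappa\right)\circ R_{\alpha_0}-\frac1{\kappa'}\cdot\frac{\dot\xi}{\xi_0'}\circ\kappa .
$$
By (\ref{mean}), $y$ has nonzero mean on $\bbT$.

The function $\mu$ is holomorphic and nonvanishing near $\ov{D^+}$. Given $e\in\OO(D)$, write $e/\mu=e^++\phi$ as in Lemma \ref{split}, and put $\JJ e=(\mu e^+,-\phi)$. Then
$$
\LL(\JJ e,0)=e+\KK\JJ e .
$$
By Montel's theorem the restriction $\OO(D'')\to\OO(D)$ is compact, so $\id+\KK\JJ$ is a Fredholm operator on $\OO(D)$. Consequently the range of $\LL$ is closed and has finite codimension.

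By (\ref{cobound}) and the irrationality of $\alpha_0$, this range contains all real trigonometric polynomials of mean zero. By Runge's theorem it then contains every element of $\OO(D'')$ of mean zero. It contains $y$, so it contains all of $\OO(D'')$. In particular it contains $\KK\JJ e$, and therefore $e$, for every $e\in\OO(D)$. Thus $\LL$ is onto. The operator $\id+\KK\JJ$ has a bounded right inverse on its range, and this range has a finite dimensional complement. It follows that $\LL$ has a bounded right inverse.

\medskip

{\it Step 5: the new family.} By the implicit function theorem in Banach spaces, the equation $E=0$ has a $C^1$ solution $(a,\phi,\tau)$. It is defined for $(\alpha,\gamma,p)$ near $(\alpha_0,\gamma_*,0)$ and vanishes at that point. On $\bbT$ the map $k$ is an analytic diffeomorphism, and the equation reads $\xi_fm_fk=v_f\gamma\xi_fkR_{-\alpha}$. In other words,
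\begin{equation}\label{conj}
m_f^{-1}\,\xi_f^{-1}\,v_f\,\gamma\,\xi_f=k\,R_\alpha\,k^{-1}.
\end{equation}

Let $U'$ be a symmetric open neighbourhood of $\Omega(c')\cup S_2^\pm$, relatively compact in $U-S_1^\pm$. For fixed $(\alpha,\gamma)$ define, along the solution,
$$
\Psi'(p)=T_K\phi+\tau P+\Psi(\hat p).
$$
This is a $C^1$ function of $p$ with values in $\OO(U-S_1^\pm)$, and $p+\Psi'(p)=f$. As $(\alpha,\gamma)\to(\alpha_0,\gamma_*)$, the function $\Psi'(0)$ tends to $f_0$ uniformly on $U-S_1^\pm$, hence in Lipschitz norm on $U'$.

Fix $\gamma\in\Delta$ close enough to $\gamma_*$. If $v=1$ then $\gamma_*=V\neq\id$, so we may assume $\gamma\neq\id$. For a large prime $q$ let $j$ be the integer nearest to $q\alpha_0$, and take $\alpha=j/q$. Then $c',U',S_2$ and the restriction of $\Psi'$ to a small ball define a family $\FF'\subset\FF$ whose center is $\epsilon$-close to $f_0$. By (\ref{conj}) it has the required property. $\diamond$

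\section{Construction of examples}

We now apply Proposition \ref{closing} infinitely many times, for suitable choices of $u$, $v$ and $\Delta$.

\subsection{Finitely generated simple groups}

Fix a finite generating set $\Sigma$ of $F$. For $\lambda\in\Lambda$ let $\Delta_\lambda$ be the normal closure of $\lambda$ in $\Lambda$. We use two kinds of triples $(u,v,\Delta)$:

\begin{enumerate}
\item[(I)] $(u,1,\Lambda)$, where $u\in F$;
\item[(II)] $(\lambda,v,\Delta_\lambda)$, where $\lambda\in\Lambda-\{\id\}$ and $v\in\Sigma$.
\end{enumerate}

The first kind will force every nontrivial normal subgroup to meet $\Lambda$. The second will force a normal subgroup meeting $\Lambda$ to be the whole group. There are countably many triples. Let $(u_n,v_n,\Delta_n)_{n\ge1}$ be a sequence in which each of them occurs infinitely often. We construct families $\FF_0\supset\FF_1\supset\cdots$ with centers $f_n$.

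\medskip

At stage $n=0$: We take any $c\in\ell$, a small disk $S$ around $c$, $U=\CC$ and $\Psi=0$.

\medskip

At stage $n\ge1$: If $(u_n)_{f_{n-1}}=\id$ we put $\FF_n=\FF_{n-1}$. Otherwise we call the stage {\it active}, and apply Proposition \ref{closing} to $\FF_{n-1}$ and $(u_n,v_n,\Delta_n)$ with $\epsilon=2^{-n}$. This gives a word
$$
W_n=m_n^{-1}\,\xi_n^{-1}\,v_n\gamma_n\,\xi_n .
$$
We choose an admissible prime $q_n$ larger than all the primes used before. If $\gamma_n$ has finite order, we also take $q_n$ larger than that order. We let $\FF_n$ be the resulting family.

\medskip

Stages of the second kind are always active. The centers $f_n$ converge uniformly on $B_{h_0}$ to a real holomorphic function $f_\infty$ with $|f_\infty'|\le1/2$. So $x_{f_\infty}\in G$. Let
$$
\Gamma=\langle\Lambda,\ x_{f_\infty}\rangle\subset G ,
$$
and let $\pi:F\to\Gamma$ be the homomorphism $u\mapsto u_{f_\infty}$. It is the identity on $\Lambda$. For every word $u$ we have $u_{f_n}\to\pi(u)$ uniformly on $\bbT$.

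\begin{lemma}\label{order}
If stage $n$ is active, then $\pi(W_n)$ has order $q_n$.
\end{lemma}

\noindent{\bf Proof:} For $i\ge n$ the center $f_i$ is a member of $\FF_n$. Hence $(W_n)_{f_i}$ has order $q_n$ and rotation number $j/q_n$, where $0<j<q_n$ does not depend on $i$. In the limit $\pi(W_n)^{q_n}=\id$. By continuity of the rotation number, $\pi(W_n)\neq\id$. $\diamond$

\medskip

\noindent{\bf Proof of Theorem \ref{simple}:} The group $\Gamma$ is generated by $\Lambda_0$, $R_{\alpha_0}$, $\exp(t_0Z)$ and $x_{f_\infty}$. It is infinite, since $\alpha_0$ is irrational. Let $N$ be a nontrivial normal subgroup of $\Gamma$.

Suppose that stage $n$ is active and $\pi(u_n)\in N$. Then $\pi(m_n)\in N$, so $\pi(W_n)$ is conjugate to $\pi(v_n)\gamma_n$ modulo $N$. By Lemma \ref{order},
\begin{equation}\label{power}
\big(\pi(v_n)\,\gamma_n\big)^{q_n}\in N .
\end{equation}

Choose a word $u$ with $\pi(u)\in N-\{\id\}$. Then $u_{f_n}\neq\id$ for all large $n$, so the triple $(u,1,\Lambda)$ occurs at an active stage $n$. By (\ref{power}), the element $\lambda=\gamma_n^{q_n}$ belongs to $N\cap\Lambda$. It is nontrivial, because $\gamma_n\neq\id$ and $q_n$ is a prime different from the order of $\gamma_n$. It follows that $\Delta_\lambda\subset N$.

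Now let $v\in\Sigma$. The triple $(\lambda,v,\Delta_\lambda)$ occurs at two different stages $n$ and $n'$, and both are active. As $\gamma_n,\gamma_{n'}\in\Delta_\lambda\subset N$, (\ref{power}) shows that $\pi(v)^{q_n}$ and $\pi(v)^{q_{n'}}$ belong to $N$. The primes $q_n$ and $q_{n'}$ are distinct, so $\pi(v)\in N$. Hence $N=\Gamma$. $\diamond$

\subsection{Uncountably many examples}

In Proposition \ref{closing} the word $W$ is chosen before the prime $q$, and any large prime may be used. This freedom gives the second theorem.

\medskip

\noindent{\bf Proof of Theorem \ref{many}:} At each active stage, once $W_n$ is chosen, allow two different values of $q_n$. Every run of the construction has infinitely many active stages, so we obtain a binary tree of choices with $2^{\aleph_0}$ branches. Each branch gives a simple group $\Gamma$ and a surjection $\pi:F\to\Gamma$. By Lemma \ref{order}, $\Gamma$ has elements of arbitrarily large prime order.

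If two branches separate at stage $n$, then the same word $W_n$ has different orders in the two groups. So the two surjections have different kernels. Since $F$ is finitely generated, it has only countably many homomorphisms to any given countable group. Hence the groups $\Gamma$ fall into $2^{\aleph_0}$ isomorphism classes. Up to isomorphism, only countably many finitely generated groups have solvable word problem, and the last assertion follows. $\diamond$

\end{document}
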